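\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,cite,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\pdet}{\operatorname{det}'}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Superlinear lower bounds for multiplication by\\ RIP and Johnson-Lindenstrauss matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Matrices with the {\it restricted isometry property} (RIP) and {\it Johnson-Lindenstrauss} (JL) matrices compress $d$-dimensional vectors while nearly preserving lengths. Many constructions can be applied in $O(d\log d)$ time, and it has been open whether $O(d)$ time is always achievable. We show that it is not, in Morgenstern's model of linear circuits with bounded coefficients. Every $(\eps,k)$-RIP matrix with at most $d/2$ rows needs $\Omega(d+r\log\log r)$ gates, where $r=k/\eps^2$. The same holds for JL matrices with failure probability $\delta\le 1/\log r$, where now $r=\eps^{-2}\log(1/\delta)$. Halving the dimension with the optimal JL guarantee therefore costs $\Omega(d\log\log d)$. Nothing is assumed about depth, memory or conditioning. Earlier superlinear size bounds in this model applied only after the matrix was scaled up by a growing factor.

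The method also shows that the {\it unitary} Fourier transform needs $\Omega(d\log\log d)$ gates in this model, even to approximate, and it bounds the measurement time of every noise-tolerant $\ell_2/\ell_1$ recovery scheme. For circuits with arbitrary coefficients whose gates are well conditioned on average, a second argument gives the tight bound $\Omega(d\log r)$ for RIP matrices with at most $d/4$ rows.

Our approach is to study the orthogonal projection onto the graph of the linear map, which we show is close to a sparse matrix whenever the map has a small circuit. The key ingredient is the determinant estimate from L\"uck's approximation theorem for $L^2$-Betti numbers.
\end{abstract}

\section{Introduction}\label{sec:intro}

{\it Compressed sensing}~\cite{CRT06,Don06} asks for a matrix $\Phi\in\C^{m\times d}$ with few rows such that every nearly sparse $x\in\C^d$ can be approximately read off from $\Phi x$. Call a vector {\it $k$-sparse} if at most $k$ of its coordinates are nonzero. The usual requirement on the decoder $\mathcal R$ is the {\it $\ell_2/\ell_1$ guarantee}. In its noise-tolerant form it demands that, for a constant $C\ge1$ and all $x\in\C^d$ and $\nu\in\C^m$,
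\begin{equation}\label{eq:l2l1}
\|\mathcal R(\Phi x+\nu)-x\|_2\le \frac{C}{\sqrt k}\inf_{y\ k\text{-sparse}}\|x-y\|_1+C\|\nu\|_2 .
\end{equation}
The standard route to \eqref{eq:l2l1} is the {\it restricted isometry property}. A matrix has the {\it $(\eps,k)$-RIP} when
\begin{equation}\label{eq:rip}
\bigl|\,\|\Phi x\|_2^2-\|x\|_2^2\,\bigr|\le\eps\|x\|_2^2\qquad\text{for every $k$-sparse }x,
\end{equation}
and the $(\eps,2k)$-RIP with a fixed $\eps<\sqrt2-1$ implies \eqref{eq:l2l1} for a suitable decoder~\cite{Can08}.

A measurement matrix has two costs. One is its number of rows. The other is the time needed to multiply by it, which is paid when encoding and again in each round of an iterative decoder such as CoSaMP~\cite{NT09}. The first cost is well understood: for constant $\eps$, the optimal number of rows is $\Theta(k\log(ed/k))$~\cite{BDDW08}. For the second there is a long list of constructions running in nearly linear time, but there has been no proof that linear time is out of reach. In this work we give one, for the standard model of linear circuits with bounded coefficients.

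\subsection{Johnson-Lindenstrauss}

The same two costs arise for the lemma of Johnson and Lindenstrauss~\cite{JL84}, which embeds $N$ points of Euclidean space into $O(\eps^{-2}\log N)$ dimensions with distortion $1+\eps$. Algorithms obtain the embedding from the following object, with $\delta$ about $1/N^2$.

\begin{definition}\label{def:jl}
A random matrix $\Phi\in\R^{m\times d}$ is an {\em $(\eps,\delta)$-JL matrix} if, for every $x\in\R^d$,
\[
\Pr\Bigl[\,\bigl|\,\|\Phi x\|_2^2-\|x\|_2^2\,\bigr|>\eps\|x\|_2^2\,\Bigr]\le\delta .
\]
\end{definition}

The optimal number of rows is of order $\min\{d,\eps^{-2}\log(1/\delta)\}$~\cite{JW13,KMN11}. To treat the two settings together, we put
\[
r=k/\eps^2\quad\text{for RIP matrices},\qquad r=\eps^{-2}\log(1/\delta)\quad\text{for JL matrices}.
\]
The ideal JL matrix would have $O(r)$ rows and embedding time $O(d)$, for all values of the parameters. When $\delta$ is a constant this is achieved by hashing the coordinates into buckets with random signs~\cite{CCF04,TZ12}. We will see that, with bounded coefficients, it becomes impossible as soon as $\delta\to0$.

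\subsection{Previous Work on the Speed of RIP/JL, and Our Contribution}\label{ssec:previous}

Ailon and Chazelle~\cite{AC09} introduced fast JL matrices. Ailon and Liberty~\cite{AL09} reached optimal dimension in time $O(d\log m)$ for $m\le d^{1/2-\gamma}$, and Krahmer and Ward~\cite{KW11} showed how to turn RIP matrices into JL matrices. Fast RIP matrices can be obtained by sampling rows of the Fourier matrix~\cite{RV08,CGV13,HR16,BIK26} or of a random circulant matrix~\cite{KMR14}. Nelson, Price and Wootters~\cite{NPW14}, whose work is our starting point, saved rows by hashing the sampled rows together, while keeping the time $O(d\log d)$ for $k\le d/\log^{O(1)}d$. Further constructions appear in~\cite{AR14,JPSSS22}. Nelson and Nguyen~\cite{NN13} proved that RIP and JL matrices cannot be very sparse, but this does not limit algorithms such as the FFT.

All of these algorithms are {\it linear circuits}: each step forms a linear combination of two earlier values. Proving superlinear bounds for unrestricted linear circuits is a notorious problem going back to Valiant~\cite{Val77}. (For recent bounds that depend on the depth, see~\cite{Tom26,Ye26}.) The classical restriction, due to Morgenstern~\cite{Mor73}, is that the coefficients be bounded. It allows FFTs, sign flips, hashing and plane rotations. Morgenstern showed that a matrix with a minor of modulus $\Delta$ needs $\Omega(\log\Delta)$ gates, which gives $\Omega(d\log d)$ for the Fourier matrix with entries of modulus one. Later spectral methods~\cite{Cha98,Pud00,Raz03} also rest on large singular values.

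These methods give no superlinear size bound for a matrix that preserves lengths. If the columns have norm about $1$, then every minor is $e^{O(d)}$, and a diagonal matrix with the same singular values has a circuit of size $O(d)$. Two lines of work have run into this obstacle. Ailon~\cite{Ail13,Ail16} stressed that Morgenstern's theorem says nothing about the unitary Fourier transform. Using a matrix entropy, he proved a bound of $\Omega((d\log d)/R)$ for algorithms in which the composition of the first $i$ steps has condition number at most $R$ for every $i$.

The closest work to ours is that of Fandina, H{\o}gsgaard and Larsen~\cite{FHL23}. They proved that if $\Phi$ is a JL matrix with $\Theta(r)$ rows, then computing the {\it scaled} matrix $\sqrt\sigma\,\Phi$ with bounded coefficients takes $\Omega(r\log\sigma)$ gates in expectation. For $\Phi$ itself this is trivial. They identify the unscaled statement as the natural one, and explain why it seems beyond the known techniques.

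\paragraph{Our Main Contribution:} We prove that with bounded coefficients, every RIP matrix with $m\le d/2$ rows needs $\Omega(d+r\log\log r)$ gates. So does every JL matrix with $m\le d/2$ and $\delta\le1/\log r$, with high probability. Taking $d$ to be a large constant times $r$ rules out linear time. We also prove that the unitary Fourier transform needs $\Omega(d\log\log d)$ gates. To our knowledge these are the first superlinear bounds for these matrices that assume only bounded coefficients.

\bigskip

The bound $d+r\log\log r$ exceeds $\Omega(d)$ only when $r$ is larger than $d/\log\log d$. We complement it with a bound for all $r$ under a different hypothesis. If the coefficients are arbitrary but the average gate amplifies rounding errors by at most $\kappa$, then an RIP matrix with $m\le d/4$ needs $\Omega((d\log r)/\kappa)$ gates. For constant $\kappa$ this matches the subsampled Hadamard transform. Figure~\ref{fig:results} collects the bounds.

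\begin{figure}[t]
\centering\footnotesize
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|l|l|l|l|}
\hline
Matrix & \# gates needed & Coefficients & Restrictions & Reference\\
\hline
$\sqrt d\;\times$ unitary Fourier & $\Omega(d\log d)$ & bounded & & \cite{Mor73}\\
\hline
Unitary Fourier & $\Omega((d\log d)/R)$ & arbitrary & condition number $R$ at every step & \cite{Ail16}\\
\hline
$\sqrt\sigma\;\times$ JL & $\Omega(r\log\sigma)$ & bounded & $m=\Theta(r)$ & \cite{FHL23}\\
\hline
RIP & $\Omega(d+r\log\log r)$ & bounded & $m\le d/2$ & Theorem~\ref{thm:rip}\\
\hline
JL & $\Omega(d+r\log\log r)$ & bounded & $m\le d/2$, $\delta\le1/\log r$ & Theorem~\ref{thm:jl}\\
\hline
$\ell_2/\ell_1$ recovery & $\Omega(d+k\log\log k)$ & bounded & $m\le d/2$ & Theorem~\ref{thm:recovery}\\
\hline
Unitary Fourier & $\Omega(d\log\log d)$ & bounded & & Theorem~\ref{thm:fourier}\\
\hline
RIP & $\Omega((d\log r)/\kappa)$ & arbitrary & $m\le d/4$, average amplification $\kappa$ & Theorem~\ref{thm:cond}\\
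\hline
\end{tabular}
\caption{Lower bounds for linear circuits of unrestricted depth.}\label{fig:results}
\end{figure}

\subsection{Notation and Preliminaries}

Let $[n]=\{1,\dots,n\}$. For matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_F$ is the Frobenius norm, $\langle A,B\rangle=\tr(B^*A)$, and $\preceq$ is the positive semidefinite order. The relations $\lesssim$ and $\gtrsim$ hide absolute constants. Logarithms are natural, $\log^+u=\max\{0,\log u\}$, and $\log\log u$ is read as $1$ when $u\le e^e$.

A {\it $K$-pattern} is a set $\Omega$ of matrix positions with at most $K$ positions in each row and in each column. We write $A_\Omega$ for the matrix that agrees with $A$ on $\Omega$ and is zero elsewhere, and $A_{\Omega^c}=A-A_\Omega$.

We use three standard facts. If every row and column of $A$ has $\ell_1$ norm at most $c$, then $\|A\|\le c$. If $0\prec A\preceq B$, then $B^{-1}\preceq A^{-1}$ and $\det A\le\det B$. Lastly, let $\pdet$ denote the product of the nonzero eigenvalues. By the Cauchy-Binet formula, $\pdet(G^*G)$ is the sum of the squared moduli of the minors of $G$ of order $\rank G$.

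\subsection{Organization}

Section~\ref{sec:tech} defines the model and states two general results: a criterion for lower bounds (Theorem~\ref{thm:general}) and the structure theorem behind it (Theorem~\ref{thm:local}). Section~\ref{sec:results} states the results of Figure~\ref{fig:results} and derives those for bounded coefficients. Sections~\ref{sec:general} and~\ref{sec:local} prove the two general results, and Section~\ref{sec:cond} proves the bound for well-conditioned circuits. The Appendix contains the probabilistic lemmas on JL matrices and a matching upper bound.

\section{Technical Overview}\label{sec:tech}

We work in the model of~\cite{Mor73,FHL23}, allowing complex coefficients even for real matrices.

\begin{definition}[Linear circuits]\label{def:circuit}
A {\em linear circuit} with $d$ inputs and $s$ gates has nodes $1,\dots,d+s$. On input $x\in\C^d$, a node $v\le d$ has value $z_v=x_v$, and a gate $v>d$ has value
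\[
z_v=\alpha_vz_{p(v)}+\beta_vz_{q(v)},
\]
where $\alpha_v,\beta_v\in\C$ and $p(v),q(v)<v$ are not necessarily distinct. The circuit {\em computes} $\Phi\in\C^{m\times d}$ if it has output nodes $o(1),\dots,o(m)$ with $z_{o(j)}=(\Phi x)_j$ for all $x$ and $j$. It is {\em bounded} if all $|\alpha_v|,|\beta_v|\le1$. We let $\LL(\Phi)$ be the least number of gates in a bounded circuit computing $\Phi$.
\end{definition}

One bounded gate can double a value, so a coefficient $\alpha$ can be simulated with $O(1+\log^+|\alpha|)$ gates. Our bounds therefore also hold with arbitrary coefficients, if each is charged for its digits before the binary point. In particular, for $\lambda\ge1$,
\begin{equation}\label{eq:scaling}
\LL(\Phi)-m\le\LL(\lambda\Phi)\le\LL(\Phi)+m\lceil\log_2\lambda\rceil ,
\end{equation}
so the customary normalization by $\sqrt{d/m}$ costs only $O(d)$ gates. An input whose column is nonzero must be an output or feed a gate, which gives the trivial bound
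\begin{equation}\label{eq:trivial}
2\LL(\Phi)+m\ge\#\{\text{nonzero columns of }\Phi\}.
\end{equation}

Our criterion is phrased in terms of the error matrix
\[
E=\Phi^*\Phi-I .
\]
If $m\le d/2$, then $-1$ is an eigenvalue of $E$ with multiplicity at least $d/2$, so $\|E\|_F^2\ge d/2$. We ask for two things. The first is that $E$ be not too much larger than this:
\begin{equation}\tag{$\star$}\label{eq:rank}
\|E\|_F^2\le d^2/\rho .
\end{equation}
The parameter $\rho$ plays the role of an effective number of rows, and necessarily $\rho\le 2d$. The second is that the unavoidable error be spread over many entries:
\begin{equation}\tag{$\star\star$}\label{eq:flat}
\sum_{(i,j)\in\Omega,\ |E_{ij}|\le K}|E_{ij}|^2\le\frac d4\qquad\text{for every $K$-pattern }\Omega\subseteq[d]^2 .
\end{equation}
Entries larger than $K$ are left out of the sum because this is convenient for JL matrices.

\begin{theorem}\label{thm:general}
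Let $\Phi\in\C^{m\times d}$ with $m\le d/2$. If \eqref{eq:rank} and \eqref{eq:flat} hold for some $\rho>0$ and $K\ge1$, then
\[
\LL(\Phi)\gtrsim d+\rho\log\log K .
\]
\end{theorem}

A matrix with a small circuit need not be close to a sparse matrix, as prefix sums show. We prove that a related matrix always is. The orthogonal projection of $\C^{d+m}$ onto the graph $\{(x,\Phi x):x\in\C^d\}$ is
\begin{equation}\label{eq:graph}
P_\Phi=\begin{pmatrix}I\\ \Phi\end{pmatrix}(I+\Phi^*\Phi)^{-1}\begin{pmatrix}I&\Phi^*\end{pmatrix},
\end{equation}
and its upper left block is $(I+\Phi^*\Phi)^{-1}$.

\begin{theorem}\label{thm:local}
Let $\Phi\in\C^{m\times d}$, let $K\ge1$, and let $P=P_\Phi$. There is a $K$-pattern $\Omega$ such that
\[
\|P_{\Omega^c}\|_F^2\lesssim\frac{\LL(\Phi)+d+m}{\log\log K}.
\]
If $\Phi$ has integer entries, the same is true when $P$ is the orthogonal projection onto $\ker\Phi$.
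\end{theorem}

Theorem~\ref{thm:general} follows by comparing $E$ with $W=(I+16\Phi^*\Phi)^{-1}$. The two matrices are strongly correlated, because they act as $-1$ and $+1$ on the large subspace $\ker\Phi$. If $\Phi$ had a small circuit, then $W$ would be nearly supported on a $K$-pattern, and by \eqref{eq:flat} the part of $E$ on that pattern is too small to produce the correlation.

To prove Theorem~\ref{thm:local}, we view a circuit with $n$ nodes as a sparse system of linear equations in the node values. Applying $P_\Phi$ amounts to a least squares problem with these equations as constraints. We replace the constraints by a quadratic penalty of weight $t$, and run $O(t^2)$ steps of gradient descent. Each step only moves information between nearby nodes, so the resulting matrix has $e^{O(t^2)}$ nonzero entries per row.

The system may be exponentially ill conditioned, so gradient descent need not be anywhere near convergence. For a bound in Frobenius norm, however, it is enough to converge in most directions. Here we use that the circuit is acyclic: the system is triangular, with determinant $1$. Its singular values are bounded above because the coefficients are, so at most $O(n/\log t)$ of them can be smaller than $t^{-\Omega(1)}$. This way of combining a determinant bound with polynomial approximation is due to L\"uck~\cite{Luc94}, who used it to compare the Betti numbers of finite covers with $L^2$-Betti numbers. The determinant thus enters differently than in Morgenstern's proof. He needs a large minor of $\Phi$, whereas we need only that the determinant of the circuit's own equations is not small.

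\section{Main Results}\label{sec:results}

We now apply the two general theorems. For RIP and JL matrices, the task is to find $\rho$ and $K$ for which \eqref{eq:rank} and \eqref{eq:flat} hold.

\subsection{RIP matrices}\label{sec:rip}

Suppose $\Phi$ has the $(\eps,k)$-RIP, with $2\le k\le d$ and $\eps\le1/2$. Every principal submatrix of $E$ of order at most $k$ then has norm at most $\eps$. Hence any $k-1$ entries from one column of $E$ have $\ell_2$ norm at most $\eps$. Splitting each column into groups of at most $k-1$ entries gives
\[
\|E\|_F^2\le d\eps^2\Bigl\lceil\frac d{k-1}\Bigr\rceil\le\frac{4d^2}{r},
\]
so \eqref{eq:rank} holds with $\rho=r/4$. The same splitting gives \eqref{eq:flat} with $K=(k-1)\lfloor1/(4\eps^2)\rfloor\ge r/16$. Theorem~\ref{thm:general} yields the following.

\begin{theorem}\label{thm:rip}
Let $2\le k\le d$, $0<\eps\le1/2$ and $r=k/\eps^2$. If $\Phi\in\C^{m\times d}$ has the $(\eps,k)$-RIP and $m\le d/2$, then
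\[
\LL(\Phi)\gtrsim d+r\log\log r .
\]
\end{theorem}

\subsection{JL matrices}

Suppose $\Phi$ is an $(\eps,\delta)$-JL matrix with $\eps\le1/4$ and $m\le d/2$, and set $\ell=\min\{\log\log r,\log(1/\delta)\}$. The next two lemmas are proved in the Appendix. In them, $\delta_0>0$ and $d_0$ are absolute constants.

\begin{lemma}\label{lem:jlrank}
If $\delta\le\delta_0$, then \eqref{eq:rank} holds with $\rho=r/11$ with probability at least $1-2\sqrt\delta$. In particular, $r\le22d$.
\end{lemma}

\begin{lemma}\label{lem:jlflat}
If $\delta\le\delta_0$ and $d_0\le d\le r\ell$, then there is $K\ge1$ with $\log\log K\gtrsim\ell$ such that \eqref{eq:flat} holds with probability $1-O(\sqrt\delta)$.
\end{lemma}

Let $\delta\le\delta_0$. When $d_0\le d\le r\ell$, Theorem~\ref{thm:general} gives $\LL(\Phi)\gtrsim d+r\ell$ with probability $1-O(\sqrt\delta)$. Otherwise $r\ell\lesssim d$, and the trivial bound suffices. Indeed, each column vanishes with probability at most $\delta$, so with probability at least $1-4\delta$ at most $d/4$ columns vanish, and then \eqref{eq:trivial} gives $\LL(\Phi)\ge d/8$. This proves the next theorem, whose probability bound can be taken to be vacuous for $\delta>\delta_0$.

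\begin{theorem}\label{thm:jl}
Let $0<\eps\le1/4$, $0<\delta<1$ and $r=\eps^{-2}\log(1/\delta)$. If $\Phi\in\R^{m\times d}$ is an $(\eps,\delta)$-JL matrix and $m\le d/2$, then with probability $1-O(\sqrt\delta)$,
\[
\LL(\Phi)\gtrsim d+r\cdot\min\{\log\log r,\ \log(1/\delta)\}.
\]
\end{theorem}

For $d=\Theta(r)$ the bound is superlinear whenever $\delta\to0$, and hashing shows that this condition is necessary.

Smooth nonlinear gates do not help. Suppose a random map preserves each fixed squared distance to within $1\pm\eps$ with probability $1-\delta$, and is computed by differentiable gates of two variables with partial derivatives bounded by $1$. Its Jacobian at the origin is an $(\eps,\delta)$-JL matrix by Fatou's lemma, and has a bounded linear circuit of the same size by the chain rule.

\subsection{Sparse recovery}

The RIP is only a sufficient condition for \eqref{eq:l2l1}, so one might hope to measure faster by giving it up. The lower bound persists.

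\begin{theorem}\label{thm:recovery}
Let $\Phi\in\C^{m\times d}$ with $m\le d/2$, and let $1\le k\le d$. Suppose that either (i) some map $\mathcal R$ satisfies \eqref{eq:l2l1}, or (ii) $\Phi$ has integer entries and some map $\mathcal R$ satisfies \eqref{eq:l2l1} for $\nu=0$. Then
\[
\LL(\Phi)\gtrsim d+\frac{k\log\log k}{C^2\log(2C)} .
\]
\end{theorem}

\begin{proof}
Taking $x=0$ and $\nu=0$ shows that $\mathcal R(0)=0$. Taking $\nu=-\Phi x$ then shows that, for all $k$-sparse $y$,
\begin{equation}\label{eq:nsp}
\|x\|_2\le C\sqrt{d/k}\,\|x-y\|_2+C\|\Phi x\|_2 .
\end{equation}
This holds for all $x$ in case (i), and for $x\in\ker\Phi$ in case (ii). In particular no column of $\Phi$ vanishes, and $\LL(\Phi)\ge d/4$.

Let $W=(I+C^2\Phi^*\Phi)^{-1}$ in case (i), and let $W$ be the projection onto $\ker\Phi$ in case (ii). Theorem~\ref{thm:local}, applied to $C\Phi$ or to $\Phi$ respectively, together with \eqref{eq:scaling}, gives a $k$-pattern $\Omega$ with
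\[
\|W_{\Omega^c}\|_F^2\lesssim\LL(\Phi)\log(2C)/\log\log k .
\]
In both cases $W$ is the identity on $\ker\Phi$, so $\|W\|_F\ge\sqrt{d/2}$. Also $\|C\Phi W\|\le1/2$, because $u/(1+u^2)\le1/2$. Apply \eqref{eq:nsp} with $x$ a column of $W$ and $y$ the same column of $W_\Omega$, and take the $\ell_2$ norm over the columns:
\[
\sqrt{d/2}\le C\sqrt{d/k}\,\|W_{\Omega^c}\|_F+\tfrac12\sqrt m .
\]
Since $m\le d/2$, we get $\|W_{\Omega^c}\|_F^2\ge k/(8C^2)$, and the theorem follows.
\end{proof}

When $k$ is a small constant times $d$, the weaker $\ell_1/\ell_1$ guarantee is achieved with $O(d)$ additions by the adjacency matrix of an expander~\cite{BGIKS08}. The two guarantees therefore have different measurement costs.

Case (ii) also has a geometric reading. Suppose that the kernel of an integer matrix with $m\le d/2$ is a Euclidean section of $\ell_1$, meaning that $\|x\|_2\le C\|x\|_1/\sqrt d$ on it for a constant $C$. Then $\|x\|_2\le2C\|x-y\|_2$ whenever $y$ is the restriction of a kernel vector $x$ to at most $d/(4C^2)$ coordinates, and the same proof gives $\LL(\Phi)=\Omega(d\log\log d)$. In particular, no matrix with $O(d)$ nonzero entries, all bounded integers, has such a kernel for large $d$. Guruswami, Manohar and Mosheiff~\cite{GMM22} proved this for random biregular sign matrices.

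\subsection{The Fourier transform}

The unitary Fourier and Hadamard matrices satisfy the hypothesis of the next theorem with $\mu=d^{-1/2}$. So does the unitary Fourier matrix of any abelian group of large order $d$.

\begin{theorem}\label{thm:fourier}
Let $U\in\C^{d\times d}$ be unitary with all $|U_{ij}|\le\mu$, where $\mu$ is at most a small absolute constant. Every $\Phi$ with $\|\Phi-U\|_F\le\frac14\|U\|_F$ satisfies $\LL(\Phi)\gtrsim d\log\log(1/\mu)$.
\end{theorem}

\begin{proof}
The projections $P_\Phi$ and $P_U$ have equal rank, and $I-P_\Phi$ annihilates the graph of $\Phi$. Hence
\[
\|P_\Phi-P_U\|_F^2=2\|(I-P_\Phi)P_U\|_F^2=\Bigl\|(I-P_\Phi)\begin{pmatrix}I\\ U\end{pmatrix}\Bigr\|_F^2=\Bigl\|(I-P_\Phi)\begin{pmatrix}0\\ U-\Phi\end{pmatrix}\Bigr\|_F^2\le\frac d{16}.
\]
The off-diagonal blocks of $P_U$ are $U/2$ and $U^*/2$, of total squared norm $d/2$. For $K=1/(2\mu^2)$, a $K$-pattern $\Omega$ captures at most $2dK\mu^2/4=d/4$ of this. Thus $\|(P_U)_{\Omega^c}\|_F\ge\sqrt d/2$, and so $\|(P_\Phi)_{\Omega^c}\|_F\ge\sqrt d/4$. Theorem~\ref{thm:local} gives $\LL(\Phi)+2d\gtrsim d\log\log K$, and the term $2d$ is absorbed when $\mu$ is small.
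\end{proof}

\subsection{Well-conditioned circuits}\label{sec:condstate}

Now allow arbitrary coefficients. For a node $v$, let $a_v$ be the row vector with $z_v=a_vx$. Let $b_v\in\C^m$ be the change in the output when $1$ is added to the value of $v$ and the later gates are evaluated as usual. Define the {\it amplification} of a gate $v$ by
\[
\kappa_v=\bigl(|\alpha_v|\,\|a_{p(v)}\|_2+|\beta_v|\,\|a_{q(v)}\|_2\bigr)\,\|b_v\|_2 .
\]
In floating point arithmetic with unit roundoff $u$, on an input of norm $1$, the rounding error made at $v$ moves the output by $O(u\kappa_v)$, to first order.

\begin{theorem}\label{thm:cond}
Let $2\le k\le d$, $0<\eps\le1/2$, $k/\eps\ge24$ and $r=k/\eps^2$. If $\Phi\in\C^{m\times d}$ has the $(\eps,k)$-RIP and $m\le d/4$, then every linear circuit computing $\Phi$ satisfies
\[
\sum_{\text{gates }v}\kappa_v\gtrsim d\log r .
\]
In particular, a circuit with average amplification at most $\kappa$ has $\Omega((d\log r)/\kappa)$ gates.
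\end{theorem}

The proof is in Section~\ref{sec:cond}. The bound is tight for $\log d\le r\le d/\log^5d$ and large $d$. In this range, $m=O(r\log^4d)$ random rows of the Hadamard matrix have the RIP with positive probability~\cite{RV08,CGV13}, and by Proposition~\ref{prop:tight} they have a circuit whose size and total amplification are both $O(d\log m)=O(d\log r)$.

The theorem carries over to JL matrices with $m\le d/4$, $\eps\le1/4$, $\delta\le(9d)^{-4}$ and $r\ge\log^2d$, for large $d$. By Lemma~\ref{lem:net}, with probability at least $1-\sqrt\delta$ such a matrix has the $(2\eps,k)$-RIP for $k=\lfloor\log(1/\delta)/(2\log(9d))\rfloor\ge2$. Here $k/\eps\gtrsim\sqrt{r/\log d}\ge r^{1/4}$, so again $\sum_v\kappa_v\gtrsim d\log r$.

\section{Proof of Theorem~\ref{thm:general}}\label{sec:general}

In this section we deduce Theorem~\ref{thm:general} from Theorem~\ref{thm:local}.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
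If column $i$ of $\Phi$ vanishes then $E_{ii}=-1$. By \eqref{eq:flat} for the diagonal pattern, there are at most $d/4$ such columns, so \eqref{eq:trivial} gives $\LL(\Phi)\ge d/8$. This proves the theorem if $\rho\log\log K\le d$. Since $\rho\le2d$, it also proves it if $K$ is below any fixed constant. We may therefore assume that $\rho\log\log K>d$ and $\log\log K\le K/18$, and hence that
\begin{equation}\label{eq:large}
\|E\|_F^2/K\le d^2/(\rho K)\le d/18 .
\end{equation}

Let $W=(I+16\Phi^*\Phi)^{-1}$, the upper left block of $P_{4\Phi}$. By \eqref{eq:scaling}, $\LL(4\Phi)+d+m\lesssim\LL(\Phi)$. Theorem~\ref{thm:local} thus provides a $K$-pattern $\Omega\subseteq[d]^2$ with
\begin{equation}\label{eq:Wlocal}
\|W_{\Omega^c}\|_F^2\lesssim\LL(\Phi)/\log\log K .
\end{equation}
Write $\tr W=wd$. Since $0\preceq W\preceq I$ and $W$ is the identity on $\ker\Phi$, we have
\[
1/2\le w\le1,\qquad\|W\|_F^2\le wd,\qquad|W_{ij}|\le1 .
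\]

We estimate $\langle E,W\rangle$ in two ways. The matrix $\Phi^*\Phi W$ has rank at most $m$ and eigenvalues in $[0,1/16]$, so
\[
-\langle E,W\rangle=\tr W-\tr(\Phi^*\Phi W)\ge wd-d/32 .
\]
For an upper bound, split the sum defining $\langle E,W\rangle$ into three parts. The positions in $\Omega$ with $|E_{ij}|\le K$ contribute at most $\sqrt{d/4}\,\|W\|_F\le d\sqrt w/2$ in modulus, by \eqref{eq:flat}. The positions in $\Omega$ with $|E_{ij}|>K$ contribute at most $\|E\|_F^2/K\le d/18$, by \eqref{eq:large}. The positions outside $\Omega$ contribute at most $d\|W_{\Omega^c}\|_F/\sqrt\rho$, by \eqref{eq:rank}. Therefore
\[
\frac{\|W_{\Omega^c}\|_F}{\sqrt\rho}\ge w-\frac{\sqrt w}2-\frac1{32}-\frac1{18}\ge\frac1{18},
\]
where the middle expression is smallest at $w=1/2$. Comparing with \eqref{eq:Wlocal} gives $\LL(\Phi)\gtrsim\rho\log\log K$.
\end{proof}

\section{Locality bound}\label{sec:local}

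This section proves Theorem~\ref{thm:local}. We begin with a form of L\"uck's estimate~\cite{Luc94}: a bounded matrix whose determinant is not small has few small eigenvalues.

\begin{lemma}\label{lem:luck}
Let $H\succeq0$ be an $n\times n$ matrix with $\pdet H\ge1$. For every $t>1$,
\[
\tr(I+tH)^{-1}\le\dim\ker H+\frac{n\log(1+\|H\|)}{\log t}.
\]
\end{lemma}

\begin{proof}
Each nonzero eigenvalue $\lambda$ of $H$ satisfies
\[
\frac{\log t}{1+t\lambda}\le\int_1^t\frac{du}{u(1+u\lambda)}\le\int_1^\infty\frac{du}{u(1+u\lambda)}=\log(1+\lambda)-\log\lambda .
\]
Sum over these eigenvalues and use $\sum\log\lambda\ge0$.
\end{proof}

The next lemma is the core of the argument. In the application, $G$ encodes the gates and $J$ picks out the inputs and outputs.

\begin{lemma}\label{lem:system}
Let $G$ be a matrix with $n$ columns, with $\|G\|\le3$ and at most three nonzero entries in each row and column. Let $J$ consist of distinct rows of the $n\times n$ identity matrix. Suppose that
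\[
\pdet(G^*G)\ge1\qquad\text{and}\qquad\det(J^*J+G^*G)\ge1 ,
\]
and let $P$ be the orthogonal projection onto $J(\ker G)$. For every integer $t\ge2$ there is a matrix $X$, supported on a $10^{10t^2}$-pattern, with
\[
\|P-X\|_F^2\le5n/\log t .
\]
\end{lemma}

\begin{proof}
Put $A=J^*J+tG^*G$, which is positive definite, and $S=JA^{-1}J^*$. From $J^*J\preceq A$ we get $\|JA^{-1/2}\|\le1$, so $0\preceq S\preceq I$. We compare $S$ first with $P$ and then with a sparse matrix.

If $z\in\ker G$, then $Az=J^*Jz$, so $SJz=Jz$. Thus $S$ fixes the range of $P$. As $S$ is positive semidefinite, it follows that $0\preceq S-P\preceq I$. The map $J$ is injective on $\ker G$ because $A$ is invertible, so $\tr P=\dim\ker G$. Using $A\preceq I+tG^*G$,
\[
\tr S=n-t\tr(GA^{-1}G^*)\le n-t\tr\bigl(G(I+tG^*G)^{-1}G^*\bigr)=\tr(I+tG^*G)^{-1}.
\]
Lemma~\ref{lem:luck} with $H=G^*G$ now gives
\begin{equation}\label{eq:SP}
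\tr(S-P)\le\frac{n\log10}{\log t}.
\end{equation}

Next, $\|A\|\le1+9t\le10t$, so $B=I-A/(10t)$ satisfies $0\preceq B\preceq I$. Let $D=10t^2$ and
\[
Y=\frac1{10t}\sum_{i=0}^{D-1}B^i=A^{-1}-A^{-1}B^D,\qquad X=JYJ^* .
\]
The matrix $G^*G$ has at most $9$ nonzero entries per row and column, so $B$ has at most $10$. Hence $Y$ and its submatrix $X$ have at most $10^D$. Both $Y$ and $A^{-1}B^D$ are positive semidefinite, so $0\preceq S-X\preceq S\preceq I$. Using $J^*J\preceq A$, and then $(1-u)^D\le1/(1+Du)$ for $0\le u\le1$,
\[
\tr(S-X)=\tr(J^*JA^{-1}B^D)\le\tr B^D\le\tr(I+tA)^{-1}.
\]
Let $H=J^*J+G^*G$. Then $H\preceq A$, $\|H\|\le10$ and $\det H\ge1$, so Lemma~\ref{lem:luck} gives
\begin{equation}\label{eq:SX}
\tr(S-X)\le\tr(I+tH)^{-1}\le\frac{n\log11}{\log t}.
\end{equation}

Two positive semidefinite matrices have nonnegative inner product, and $\|Z\|_F^2\le\tr Z$ whenever $0\preceq Z\preceq I$. By \eqref{eq:SP} and \eqref{eq:SX},
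\[
\|P-X\|_F^2\le\|S-P\|_F^2+\|S-X\|_F^2\le\frac{n\log110}{\log t}\le\frac{5n}{\log t}. \qedhere
\]
\end{proof}

It remains to turn a circuit into such a system.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Take a bounded circuit for $\Phi$ with $s=\LL(\Phi)$ gates. We modify it using copy gates, which have a single incoming wire with coefficient $1$. First give each output its own new copy gate. The outputs are now distinct gates with no outgoing wires, and there are at most $2s+m$ wires. Then replace each node with $f\ge3$ outgoing wires by a chain consisting of that node and $f-1$ copy gates, each member of which supplies one of the $f$ wires. The new circuit has $n\le d+3s+2m$ nodes, each with at most two incoming and two outgoing wires.

Let $G_0$ be the $(n-d)\times n$ matrix of the gate equations $z_v-\alpha_vz_{p(v)}-\beta_vz_{q(v)}=0$. Let $J_{\rm in}$ and $J_{\rm out}$ select the input and output coordinates. The $n\times n$ matrix
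\[
M=\begin{pmatrix}J_{\rm in}\\ G_0\end{pmatrix}
\]
is lower triangular with unit diagonal, and so is the square block $T$ of $G_0$ formed by the columns of the gates. For the two assertions of the theorem we take, respectively,
\[
G=G_0,\quad J=\begin{pmatrix}J_{\rm in}\\ J_{\rm out}\end{pmatrix}\qquad\text{and}\qquad G=\begin{pmatrix}G_0\\ J_{\rm out}\end{pmatrix},\quad J=J_{\rm in}.
\]
Then $J(\ker G)$ is the graph of $\Phi$ in the first case and $\ker\Phi$ in the second.

We check the hypotheses of Lemma~\ref{lem:system}. In both cases each row and column of $G$ has at most three nonzero entries and $\ell_1$ norm at most $3$, so $\|G\|\le3$. In both cases $J^*J+G^*G\succeq M^*M$, and $\det M=1$. In the first case $\det T=1$ is a minor of $G$ of order $\rank G$, so $\pdet(G^*G)\ge1$. In the second case the Schur complement of $T$ in $G$ is $\Phi$. Hence $\rank G=n-d+\rank\Phi$, and the minors of $G$ that contain $T$ are, up to sign, the minors of $\Phi$. One of order $\rank G$ is thus a nonzero integer, and again $\pdet(G^*G)\ge1$.

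If $K$ is below a fixed constant, take $\Omega=\emptyset$ and use $\|P\|_F^2\le d$. Otherwise let $t$ be the largest integer with $10^{10t^2}\le K$, so that $t\ge2$ and $\log t\gtrsim\log\log K$. Let $\Omega$ be the support of the matrix $X$ from Lemma~\ref{lem:system}. Then $\|P_{\Omega^c}\|_F^2\le\|P-X\|_F^2\lesssim n/\log\log K$.
\end{proof}

We remark that, as with the help gates of~\cite{Cha98}, some gates may be exempt from the bound on coefficients. If $h$ gates are exempt, setting their coefficients to zero changes $\Phi$ by a matrix of rank at most $h$, and so changes $P_\Phi$ by at most $\sqrt{2h}$ in Frobenius norm. The first assertion of Theorem~\ref{thm:local} then holds with an extra term $O(h)$. Consequently, for a small constant $c>0$, Theorems~\ref{thm:rip} and~\ref{thm:jl} tolerate $cr$ gates with arbitrary coefficients, and Theorem~\ref{thm:fourier} tolerates $cd$.

\section{Amplification bound}\label{sec:cond}

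This section proves Theorem~\ref{thm:cond}. Like Ailon~\cite{Ail13,Ail16}, we follow an entropy-like quantity through the circuit. We use the almost linear map of Kalton and Peck~\cite{KP79}, truncated so that its values are sparse. The truncation lets us use the RIP in place of the operator norm of $\Phi$, which is at least of order $\sqrt{d/m}$.

Fix an integer $K\ge2$. For a row vector $a\in\C^d$ define $\Psi(a)\in\C^d$ by
\[
\Psi(a)_i=a_i\log^+\frac{\sqrt K\,|a_i|}{\|a\|_2},\qquad\Psi(0)=0 .
\]
Then $\Psi(a)$ is $K$-sparse, $\Psi(\alpha a)=\alpha\Psi(a)$ for $\alpha\in\C$, and the logarithmic factor is at most $\frac12\log K$. The following estimate is of the kind proved in~\cite{KP79}.

\begin{lemma}\label{lem:kp}
For all $a,a'\in\C^d$, we have $\|\Psi(a+a')-\Psi(a)-\Psi(a')\|_2\le3(\|a\|_2+\|a'\|_2)$.
\end{lemma}

\begin{proof}
Let $\sigma=\|a\|_2+\|a'\|_2$, which we may assume is positive. Put $\zeta_i=|a_i|+|a_i'|$, so that $\|\zeta\|_2\le\sigma$, and let $\lambda_i=\log^+(\sqrt K\zeta_i/\sigma)$. Let $c$ be one of $a$, $a'$ and $a+a'$. Then $|c_i|\le\zeta_i$ and $\|c\|_2\le\sigma$. Since $|\log^+u-\log^+u'|\le|\log(u/u')|$, for $c_i\ne0$ we have
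\[
|\Psi(c)_i-\lambda_ic_i|\le|c_i|\log\frac{\zeta_i}{|c_i|}+|c_i|\log\frac{\sigma}{\|c\|_2}.
\]
By the inequality $u\log(u'/u)\le u'/e$, each of the two terms has $\ell_2$ norm at most $\sigma/e$. So $\Psi(c)$ is within $2\sigma/e$ of $(\lambda_ic_i)_i$. The latter vector is linear in $c$, and the lemma follows with the constant $6/e\le3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
Let $g=\lfloor1/(2\eps)\rfloor$ and $K=g\lfloor k/2\rfloor$. Then $K\ge k/(12\eps)\ge2$, and so $\log K\gtrsim\log r$. A principal submatrix of $E$ of order at most $K$ splits into a $g\times g$ array of blocks, each contained in a principal submatrix of order at most $k$. Its norm is therefore at most $g\eps\le1/2$, and
\begin{equation}\label{eq:upper}
\|\Phi x\|_2^2\le\tfrac32\|x\|_2^2\qquad\text{for every $K$-sparse }x .
\end{equation}
Splitting into three pieces, we get $\|\Phi x\|_2^2\le\frac92\|x\|_2^2$ for every $3K$-sparse $x$.

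For each gate $v$ let
\[
\xi_v=\Psi(a_v)-\alpha_v\Psi(a_{p(v)})-\beta_v\Psi(a_{q(v)}) .
\]
This row vector is $3K$-sparse, and $\|\xi_v\|_2\|b_v\|_2\le3\kappa_v$ by Lemma~\ref{lem:kp}. At an input node $v$ we have $\Psi(a_v)=(\frac12\log K)\,a_v$. So the vectors $\Psi(a_v)$ obey the same recurrence as the vectors $a_v$, except that the inputs are multiplied by $\frac12\log K$ and the error $\xi_v$ is added at gate $v$. Let $\Psi(\Phi)$ denote the result of applying $\Psi$ to each row of $\Phi$. Reading off the outputs,
\begin{equation}\label{eq:telescope}
\Psi(\Phi)=\bigl(\tfrac12\log K\bigr)\Phi+\sum_{\text{gates }v}b_v\xi_v .
\end{equation}

Take the inner product of \eqref{eq:telescope} with $\Phi$. By \eqref{eq:upper}, any $K$ entries from one row of $\Phi$ have squared $\ell_2$ norm at most $3/2$. Hence
\[
0\le\langle\Psi(\Phi),\Phi\rangle\le\tfrac12\log K\cdot\tfrac32m\le\tfrac3{16}\,d\log K .
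\]
Every column of $\Phi$ has squared norm at least $1/2$, so the first term on the right of \eqref{eq:telescope} contributes at least $\frac14d\log K$. Finally,
\[
|\langle b_v\xi_v,\Phi\rangle|\le\|b_v\|_2\,\|\Phi\xi_v^*\|_2\le\sqrt{9/2}\cdot3\kappa_v\le7\kappa_v .
\]
Therefore $7\sum_v\kappa_v\ge\frac1{16}d\log K\gtrsim d\log r$.
\end{proof}

\section{Conclusion}

We have shown that, with bounded coefficients, neither RIP matrices nor JL matrices of optimal dimension can be applied in linear time for all parameters, and that the same is true of the unitary Fourier transform. For well-conditioned circuits, the running time $O(d\log m)$ of the subsampled Hadamard transform is optimal.

We do not know whether $\log\log r$ is the right factor. The identity matrix placed next to the unitary Fourier matrix is an RIP matrix with $k=2$ and $r=d$, and its complexity lies between $d\log\log d$ and $d\log d$. The upper end should not be taken for granted, since the Fourier transform has recently been computed in $o(d\log d)$ operations with unrestricted coefficients~\cite{Ope26}. One of our logarithms comes from the growth of neighborhoods in the circuit and the other from Lemma~\ref{lem:luck}, and the second seems the natural place to look for an improvement. Our arguments also leave open the case of circuits that have both many large coefficients and large amplification.

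\begin{thebibliography}{99}\small

\bibitem{Ail13} N.~Ailon. A lower bound for Fourier transform computation in a linear model over $2\times2$ unitary gates using matrix entropy. {\it Chicago J. Theoret. Comput. Sci.}, 2013. arXiv:1305.4745.

\bibitem{Ail16} N.~Ailon. An $\Omega((n\log n)/R)$ lower bound for Fourier transform computation in the $R$-well conditioned model. {\it ACM Trans. Comput. Theory}, 8(1), 2016. arXiv:1403.1307.

\bibitem{AC09} N.~Ailon and B.~Chazelle. The fast Johnson-Lindenstrauss transform and approximate nearest neighbors. {\it SIAM J. Comput.}, 39(1), 2009.

\bibitem{AL09} N.~Ailon and E.~Liberty. Fast dimension reduction using Rademacher series on dual BCH codes. {\it Discrete Comput. Geom.}, 42(4), 2009.

\bibitem{AR14} N.~Ailon and H.~Rauhut. Fast and RIP-optimal transforms. {\it Discrete Comput. Geom.}, 52(4), 2014.

\bibitem{BDDW08} R.~Baraniuk, M.~Davenport, R.~DeVore, and M.~Wakin. A simple proof of the restricted isometry property for random matrices. {\it Constr. Approx.}, 28(3), 2008.

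\bibitem{BGIKS08} R.~Berinde, A.~Gilbert, P.~Indyk, H.~Karloff, and M.~Strauss. Combining geometry and combinatorics: a unified approach to sparse signal recovery. In {\it Allerton}, 2008.

\bibitem{BIK26} W.~Burstein, A.~Iosevich, and B.~Krause. Fourier ratio and restricted isometry via entropic descent. arXiv:2609.22568, 2026.

\bibitem{Can08} E.~Cand\`es. The restricted isometry property and its implications for compressed sensing. {\it C. R. Math. Acad. Sci. Paris}, 346, 2008.

\bibitem{CRT06} E.~Cand\`es, J.~Romberg, and T.~Tao. Robust uncertainty principles: exact signal reconstruction from highly incomplete frequency information. {\it IEEE Trans. Inform. Theory}, 52(2), 2006.

\bibitem{CCF04} M.~Charikar, K.~Chen, and M.~Farach-Colton. Finding frequent items in data streams. {\it Theoret. Comput. Sci.}, 312(1), 2004.

\bibitem{Cha98} B.~Chazelle. A spectral approach to lower bounds with applications to geometric searching. {\it SIAM J. Comput.}, 27(2), 1998.

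\bibitem{CGV13} M.~Cheraghchi, V.~Guruswami, and A.~Velingker. Restricted isometry of Fourier matrices and list decodability of random linear codes. {\it SIAM J. Comput.}, 42(5), 2013.

\bibitem{Don06} D.~Donoho. Compressed sensing. {\it IEEE Trans. Inform. Theory}, 52(4), 2006.

\bibitem{FHL23} O.~N.~Fandina, M.~M.~H{\o}gsgaard, and K.~G.~Larsen. Barriers for faster dimensionality reduction. In {\it STACS}, 2023. arXiv:2207.03304.

\bibitem{GMM22} V.~Guruswami, P.~Manohar, and J.~Mosheiff. $\ell_p$-spread and restricted isometry properties of random sparse biregular matrices. In {\it CCC}, 2022.

\bibitem{HR16} I.~Haviv and O.~Regev. The restricted isometry property of subsampled Fourier matrices. In {\it SODA}, 2016.

\bibitem{JPSSS22} V.~Jain, N.~Pillai, A.~Sah, M.~Sawhney, and A.~Smith. Fast and memory-optimal dimension reduction using Kac's walk. {\it Ann. Appl. Probab.}, 32(5), 2022.

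\bibitem{JW13} T.~S.~Jayram and D.~Woodruff. Optimal bounds for Johnson-Lindenstrauss transforms and streaming problems with subconstant error. {\it ACM Trans. Algorithms}, 9(3), 2013.

\bibitem{JL84} W.~Johnson and J.~Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. {\it Contemp. Math.}, 26, 1984.

\bibitem{KP79} N.~Kalton and N.~Peck. Twisted sums of sequence spaces and the three space problem. {\it Trans. Amer. Math. Soc.}, 255, 1979.

\bibitem{KMN11} D.~Kane, R.~Meka, and J.~Nelson. Almost optimal explicit Johnson-Lindenstrauss families. In {\it RANDOM}, 2011.

\bibitem{KMR14} F.~Krahmer, S.~Mendelson, and H.~Rauhut. Suprema of chaos processes and the restricted isometry property. {\it Comm. Pure Appl. Math.}, 67(11), 2014.

\bibitem{KW11} F.~Krahmer and R.~Ward. New and improved Johnson-Lindenstrauss embeddings via the restricted isometry property. {\it SIAM J. Math. Anal.}, 43(3), 2011.

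\bibitem{LN16} K.~G.~Larsen and J.~Nelson. The Johnson-Lindenstrauss lemma is optimal for linear dimensionality reduction. In {\it ICALP}, 2016.

\bibitem{Luc94} W.~L\"uck. Approximating $L^2$-invariants by their finite-dimensional analogues. {\it Geom. Funct. Anal.}, 4(4), 1994.

\bibitem{Mor73} J.~Morgenstern. Note on a lower bound on the linear complexity of the fast Fourier transform. {\it J. ACM}, 20(2), 1973.

\bibitem{NT09} D.~Needell and J.~Tropp. CoSaMP: iterative signal recovery from incomplete and inaccurate samples. {\it Appl. Comput. Harmon. Anal.}, 26(3), 2009.

\bibitem{NN13} J.~Nelson and H.~L.~Nguyen. Sparsity lower bounds for dimensionality reducing maps. In {\it STOC}, 2013.

\bibitem{NPW14} J.~Nelson, E.~Price, and M.~Wootters. New constructions of RIP matrices with fast multiplication and fewer rows. In {\it SODA}, 2014.

\bibitem{Ope26} OpenAI. An explicit power saving for the exact discrete Fourier transform. Preprint, \url{github.com/openai/math}, 2026.

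\bibitem{Pud00} P.~Pudl\'ak. A note on the use of determinant for proving lower bounds on the size of linear circuits. {\it Inform. Process. Lett.}, 74, 2000.

\bibitem{Raz03} R.~Raz. On the complexity of matrix product. {\it SIAM J. Comput.}, 32(5), 2003.

\bibitem{RV08} M.~Rudelson and R.~Vershynin. On sparse reconstruction from Fourier and Gaussian measurements. {\it Comm. Pure Appl. Math.}, 61(8), 2008.

\bibitem{TZ12} M.~Thorup and Y.~Zhang. Tabulation-based 5-independent hashing with applications to linear probing and second moment estimation. {\it SIAM J. Comput.}, 41(2), 2012.

\bibitem{Tom26} T.~S.~Tomar. Lower bounds for inner product and Kronecker powers: composite moduli, threshold gates, and linear circuits of every depth. arXiv:2612.00720, 2026.

\bibitem{Val77} L.~Valiant. Graph-theoretic arguments in low-level complexity. In {\it MFCS}, 1977.

\bibitem{Ye26} L.~Ye. New perspectives on depth-2 linear circuits. arXiv:2612.05835, 2026.

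\end{thebibliography}

\appendix
\section*{Appendix}

The first lemma is the standard passage from JL to RIP; see~\cite{BDDW08}.

\begin{lemma}\label{lem:net}
For $k\le d$, an $(\eps,\delta)$-JL matrix has the $(2\eps,k)$-RIP except with probability $(9d)^k\delta$.
\end{lemma}

\begin{proof}
The unit sphere of $\R^k$ has a $1/4$-net with at most $9^k$ points, and the norm of a real symmetric matrix is at most twice the largest modulus of its quadratic form on such a net. Take a union bound over the net points for each of the at most $d^k$ supports.
\end{proof}

The next two proofs use a bilinear form of Definition~\ref{def:jl}. For unit vectors $x,y$ we have $4x^TEy=(x+y)^TE(x+y)-(x-y)^TE(x-y)$ and $\|x+y\|_2^2+\|x-y\|_2^2=4$. So for all $x,y\in\R^d$,
\begin{equation}\label{eq:bilinear}
\Pr\bigl[\,|x^TEy|>\eps\|x\|_2\|y\|_2\,\bigr]\le2\delta .
\end{equation}
The same bound holds when $x$ and $y$ are random and independent of $\Phi$. The idea of bounding a Frobenius norm with random test vectors is taken from~\cite{LN16,FHL23}.

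\begin{proof}[Proof of Lemma~\ref{lem:jlrank}]
Let $x$ be a standard Gaussian vector and $y$ an independent uniform sign vector. By \eqref{eq:bilinear} and Markov's inequality, with probability at least $1-2\sqrt\delta$ over $\Phi$, the event in \eqref{eq:bilinear} has conditional probability at most $\sqrt\delta$. Fix such a $\Phi$.

We have $\E\|Ey\|_2^2=\|E\|_F^2$ and $\E\|Ey\|_2^4\le3\|E\|_F^4$. By the Paley-Zygmund inequality, $\|Ey\|_2^2\ge\|E\|_F^2/2$ with probability at least $1/12$. Given such a $y$, write $x=g\,Ey/\|Ey\|_2+x'$ with $x'\perp Ey$. Then $g$ is a standard Gaussian independent of $x'$, and $\|x'\|_2^2\le2d$ with probability at least $1/2$. Let $\tau^2=\frac12\log(1/\delta)$. Then $\Pr[|g|\ge\tau]=\delta^{1/4+o(1)}$ as $\delta\to0$, which exceeds $24\sqrt\delta$ for $\delta\le\delta_0$. The three events thus hold together with probability greater than $\sqrt\delta$, so for some outcome
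\[
\eps\ge\frac{|x^TEy|}{\|x\|_2\|y\|_2}=\frac{|g|}{\|x\|_2}\cdot\frac{\|Ey\|_2}{\sqrt d}\ge\frac{\tau}{\sqrt{\tau^2+2d}}\cdot\frac{\|E\|_F}{\sqrt{2d}} .
\]
Rearranging, $\|E\|_F^2\le2\eps^2d+8d^2/r$. Since $2\eps^2d\le d/8\le\|E\|_F^2/4$, we get $\|E\|_F^2\le11d^2/r$. Comparing with $\|E\|_F^2\ge d/2$ gives $r\le22d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:jlflat}]
From $d\le r\ell$ and $r\le22d$ we get, for $d\ge d_0$,
\[
r\ge d^{3/4},\qquad\eps^2d\le\log^2(1/\delta),\qquad1/\eps\le\sqrt{22d}.
\]
Suppose first that $\log(1/\delta)\ge\sqrt d$. By Lemma~\ref{lem:net}, $\Phi$ has the $(1/2,k)$-RIP with $k=\lceil d^{1/4}\rceil$ except with probability $\sqrt\delta$. As in Section~\ref{sec:rip}, this gives \eqref{eq:flat} with $K=k-1$, and $\log\log K\gtrsim\log\log r$.

Suppose now that $\log(1/\delta)<\sqrt d$, so that $\eps\le d^{-1/8}$. Take
\[
K=\min\{d^{1/8},\ \exp(\delta^{-1/4})\}.
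\]
Then $\log\log K\gtrsim\ell$ and $\eps\le1/K\le1/8$. Let $\Omega$ be a $K$-pattern, depending on $\Phi$, that maximizes the sum in \eqref{eq:flat}. Let $\mathcal T$ be the set of $t\in\{1,2,4,\dots\}$ with $1/(2K)\le\eps t\le K$. We have $|\mathcal T|\lesssim\delta^{-1/4}$, and $Kt\le K^2/\eps\le d$ for $t\in\mathcal T$. For such $t$ define
\[
\Gamma_t=\{(i,j)\in\Omega:|E_{ij}|>\eps t\},\qquad\gamma_t=(t/d)^2|\Gamma_t| .
\]
The entries in $\Omega$ of modulus at most $1/K$ contribute at most $Kd/K^2\le d/8$ to the sum in \eqref{eq:flat}. Every other entry in that sum satisfies $\eps t<|E_{ij}|\le2\eps t$ for some $t\in\mathcal T$. The sum is therefore at most
\begin{equation}\label{eq:dyadic}
\frac d8+4\eps^2d^2\sum_{t\in\mathcal T}\gamma_t\le\frac d8+4d\log^2(1/\delta)\sum_{t\in\mathcal T}\gamma_t .
\end{equation}

Fix $t\in\mathcal T$ and condition on $\Phi$. Let $S$ and $S'$ be independent uniform subsets of $[d]$ of size $t$, and let $Z=|\Gamma_t\cap(S\times S')|$. Then $\E Z=\gamma_t$. Two distinct positions both lie in $S\times S'$ with probability at most $(t/d)^3$ if they share a row or a column, and at most $(t/d)^4$ otherwise. Hence $\E Z^2\le\gamma_t(1+2Kt/d+\gamma_t)\le\gamma_t(3+\gamma_t)$, and the second moment method gives
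\[
\Pr[Z>0]\ge\frac{\gamma_t}{3+\gamma_t}\ge\frac14\min\{\gamma_t,1\}.
\]
Let $x$ and $y$ have independent uniform signs on $S$ and $S'$ respectively, and zeros elsewhere. If $Z>0$, pick $(i,j)\in\Gamma_t\cap(S\times S')$. Whatever the other signs are, $E_{ij}$ is the average of $x_iy_j\,x^TEy$ over the four values of $(x_i,y_j)$. So with probability at least $1/4$ we have $|x^TEy|\ge|E_{ij}|>\eps t=\eps\|x\|_2\|y\|_2$.

Averaging over $\Phi$ and comparing with \eqref{eq:bilinear} gives $\E\min\{\gamma_t,1\}\le32\delta$. Summing over $\mathcal T$ and applying Markov's inequality, we get $\sum_t\min\{\gamma_t,1\}\le\delta^{1/4}$ except with probability $O(\sqrt\delta)$. In that event every $\gamma_t$ is less than $1$, so $\sum_t\gamma_t\le\delta^{1/4}$, and \eqref{eq:dyadic} is at most $d/4$ for $\delta\le\delta_0$.
\end{proof}

Finally, we check that the trimmed Hadamard transform of~\cite{AL09} attains the bound of Theorem~\ref{thm:cond}.

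\begin{prop}\label{prop:tight}
Let $d$ be a power of two and $2\le m\le d$. Let $\Phi$ consist of $m$ rows of the $d\times d$ Walsh-Hadamard matrix, scaled to have entries $\pm1/\sqrt m$. Then $\Phi$ has a linear circuit with $O(d\log m)$ gates and $\sum_v\kappa_v=O(d\log m)$.
\end{prop}

\begin{proof}
Take the butterfly circuit with gates $(z\pm z')/\sqrt2$, keep only the gates on which the chosen outputs depend, and multiply each output by $\sqrt{d/m}$. An output depends on $d/2^i$ gates of level $i$, so that level retains $n_i\le\min\{d,md/2^i\}$ gates. Within one level the vectors $a_v$ are orthonormal and $\Phi=\sum_vb_va_v$, so $\sum_v\|b_v\|_2^2=\|\Phi\|_F^2=d$. The level therefore contributes $\sqrt2\sum_v\|b_v\|_2\le\sqrt{2dn_i}$ to the total amplification. Both $\sum_in_i$ and $\sum_i\sqrt{dn_i}$ are $O(d\log m)$. The last $m$ gates contribute $\sqrt{dm}\le d$.
\end{proof}

\end{document}
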